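# From the Painlevé test to the Painlevé property and to algebraic spaces of initial conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two global theorems on polynomial differential systems of arbitrary dimension. First, for systems whose weighted leading part is integrable with compact level sets, the Painlevé test on the principal balances is necessary and sufficient for the Painlevé property. The full system may be nonautonomous, and no Lax pair or first integral is assumed for it. Second, every polynomial system with rational coefficients and the Painlevé property has a complete phase space that is an algebraic space of finite type. Finitely many algebraic changes of variables resolve all its poles, including the lower balances.

## 1. Results

Let $\Omega\subset\mathbb C$ be a domain, put $X=\Omega\times\mathbb C^n$, and consider
$$u'=f(t,u),\qquad f_i\in\mathcal O(\Omega)[u_1,\dots,u_n].\tag{1}$$
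The system has the **Painlevé property** if every local solution continues meromorphically along every path in $\Omega$.

Hu and Yan [HY] proved that a principal balance can be regularized by a change of variables. They stress that this result is local and does not treat lower balances. Two questions remain. Does the test imply the Painlevé property? Can the whole phase space be completed?

### 1.1 The test

Give $u_i$ a positive integer weight $k_i$. As in [HY], call (1) **Fuchsian** if $f_i$ has weighted degree at most $k_i+1$. Let $g_i$ be its part of degree exactly $k_i+1$. Write $k=\operatorname{diag}(k_i)$ and $\lambda^k=\operatorname{diag}(\lambda^{k_i})$.

Substituting $u=(t-t_1)^{-k}\big(c+\sum_{j\ge1}a_j(t-t_1)^j\big)$ gives
$$kc+g(t_1,c)=0,\qquad (j-K)a_j=E_j(t_1,c,a_1,\dots,a_{j-1}),\tag{2}$$
where $K=k+\partial_ug(t_1,c)$. Let $\mathcal C$ be the set of solutions $(t_1,c)$ of the first equation with $c\neq0$. On $\mathcal C$, Euler's identity gives $K(kc)=-kc$.

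A **principal family** is an open subset of $\mathcal C$ with two properties:

- On it, $K$ is diagonalizable with constant eigenvalues: $-1$ once, and integers $j\geq0$ with multiplicities $m_j$.
- It is a complex manifold of dimension $1+m_0$.

The system **passes the Painlevé test** if, on every principal family, each linear equation in (2) is solvable whatever solutions were chosen for the earlier ones. These are the usual compatibility conditions at the resonances. Nothing is required at the other points of $\mathcal C$.

### 1.2 Sufficiency of the test

The **dominant system** is the autonomous system
$$dv/ds=g(t,v),\qquad dt/ds=0$$
on $X$. Consider data consisting of:

- a nonempty complex manifold $W$ with a holomorphic vector field $V$;
- a proper holomorphic map $h$ from $W$ to a ball $B$, constant on the orbits of $V$;
- a holomorphic function $t:W\to\Omega$ and meromorphic functions $v_1,\dots,v_n$ on $W$, with total polar set $\Theta$.

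We call the dominant system **compactly integrable** if there are such data satisfying:

- **(C1)** $(t,v)$ embeds $W\setminus\Theta$ as an open subset of $X$ and carries $V$ to the dominant system.
- **(C2)** No orbit of $V$ is contained in $\Theta$.
- **(C3)** The pole order of $v_i$ along each component of $\Theta$ is at most $k_i$.

The ball may be arbitrarily small, so nothing is assumed about degenerate level sets.

Call the dominant system **a.c.i.** if (C1) holds with $h$ a holomorphic family of compact complex tori. Algebraically completely integrable systems in the sense of Adler and van Moerbeke give such families. By Proposition 5, an a.c.i. system is compactly integrable as soon as (C3) holds, and (C3) is automatic if $g(t,\cdot)$ vanishes only at the origin.

> **Theorem A.** Let (1) be Fuchsian with compactly integrable dominant system. Then (1) has the Painlevé property if and only if it passes the Painlevé test.

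### 1.3 The complete phase space

Let $M$ be the set of pairs $(t_0,\gamma)$, where $\gamma$ is a germ of meromorphic solution at $t_0\in\Omega$. Identify $X$ with the set of holomorphic germs, and put $D=\partial_t+f\cdot\partial_u$. The next theorem assumes neither weights nor integrability.

> **Theorem B.** Let (1) have the Painlevé property.
>
> **(a)** $M$ is a complex manifold, the $u_i$ are meromorphic on it, and $M\setminus X$ is their polar hypersurface. The field $D$ extends holomorphically to $M$, with no orbit contained in $M\setminus X$. Every path in $\Omega$ lifts along $D$ from every point above its origin.
>
> **(b)** Suppose $\mathbb C\setminus\Omega$ is finite and the coefficients of $f$ are rational. Then $M$ is the analytification of a smooth separated algebraic space of finite type, in which $X$ is Zariski open and on which $D$ is algebraic. The orders of all poles of all solutions are uniformly bounded.

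Conversely, a space as in (a) clearly forces the Painlevé property. So for the systems of Theorem A with rational coefficients, passing the test, having the Painlevé property, and having a complete algebraic phase space are equivalent.

### 1.4 Previous results and what is new

Necessity of the test goes back to Kowalevski and Painlevé. Local regularization of principal balances is proved in [HY] and by Chiba [C]. The global results I know are of four kinds.

1. **Second order.** Hukuhara, Hinkkanen–Laine, Steinmetz, Shimomura and others gave direct proofs for the Painlevé equations. Filipuk–Halburd [FH] and Kecker [K] showed that resonance conditions control the movable singularities in classes of two-dimensional systems. These proofs use specially constructed auxiliary functions.
2. **Systems with a Lax pair.** In higher dimension, the Painlevé property has been obtained from isomonodromy (Miwa, Malgrange) or from soliton theory [DSS].
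3. **Autonomous integrable systems.** Adler and van Moerbeke [AvM] relate Laurent solutions to completion by tori when the system itself has enough first integrals.
4. **Spaces of initial conditions.** Algebraic ones were constructed for particular families by Okamoto, Kimura, Inaba–Iwasaki–Saito and others. Ercolani and Siggia [ES] proposed a general completion procedure for Hamiltonian systems.

To my knowledge, the sufficiency in Theorem A and all of Theorem B(b) are new. Theorem B(a) is essentially Palais's globalization of a local flow.

The rescaling used below is that of Painlevé and Boutroux, and the drift estimate is in the spirit of classical averaging. The main new step uses pluripotential theory to pass from an estimate near one compact level set to an estimate for all solutions.

## 2. Local analysis

In Sections 2–4 the system is Fuchsian. Put
$$F(t,v,\varepsilon)=\varepsilon^{k+1}f(t,\varepsilon^{-k}v).$$
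This is polynomial in $(v,\varepsilon)$, and $F(t,v,0)=g(t,v)$. On $Y=X\times\mathbb C$ consider
$$\frac{dt}{ds}=\varepsilon,\qquad \frac{dv}{ds}=F(t,v,\varepsilon),\qquad\frac{d\varepsilon}{ds}=0.\tag{3}$$
For $\varepsilon=0$ this is the dominant system. For $\varepsilon\ne0$ its solutions are $v(s)=\varepsilon^ku(t_1+\varepsilon s)$, where $u$ solves (1).

The substitution $v=s^{-k}z$ gives
$$sz'=kz+F(t_1+\varepsilon s,z,\varepsilon s).\tag{4}$$
Power series solutions of (4) obey a recursion of the form (2), with the same $K$ and with $E_j$ now polynomial in $\varepsilon$. For $\varepsilon\neq0$ this recursion is equivalent to (2) through $a_j\mapsto\varepsilon^ja_j$.

The following lemma is classical.

**Lemma 1.** Consider $sz'=A(s,z,q)$, with $A$ holomorphic and $q$ a parameter.

(a) A formal solution $\sum_{j\ge0} a_j(q)s^j$, with coefficients holomorphic on a neighbourhood of $q_0$, converges to a holomorphic function near $(0,q_0)$.

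(b) Fix $q$, and let $a_0+\sum_{j\ge1}a_j(\log s)s^j$ be a formal solution with polynomials $a_j$. For each large $N$, some true solution on an interval $0<s<\delta$ differs from the $N$-th partial sum by $O(s^N)$.

*Proof.* Let $K=\partial_zA(0,a_0,q)$, take $N\geq\|K\|+1$, and let $\hat z$ be the $N$-th partial sum. Setting $z=\hat z+s^Ny$ gives
$$sy'+(N-K)y=G(s,y),$$
where $G$ and $\partial_yG$ are $O(|s|^{1/2})$ for $|y|\le1$. For small $\delta$, the operator
$$y\longmapsto\int_0^1\sigma^{N-1-K}G(\sigma s,y(\sigma s))\,d\sigma$$
is a contraction on the continuous functions on $(0,\delta)$ bounded by $1$. Its fixed point proves (b).

In case (a), $G$ is holomorphic, and we use the same contraction on holomorphic functions of $(s,q)$. The resulting solution has the given Taylor series, because $y(0)=0$ and the recursion is uniquely solvable for $j>N$. ∎

**Proof of necessity in Theorem A.** Suppose $c,a_1,\dots,a_{j-1}$ solve the first equations of (2), but the $j$-th equation is unsolvable. For every $i$, the operator $i-K+d/d\ell$ is surjective on $\mathbb C[\ell]^n$. Hence the series continues as a formal solution of (4), for $\varepsilon=1$, with coefficients polynomial in $\ell=\log s$. The polynomial $a_j$ is nonconstant. Lemma 1(b) gives a true solution
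$$z=c+\dots+a_{j-1}s^{j-1}+a_j(\log s)s^j+o(s^j)\qquad(s\downarrow0),$$
which is not meromorphic at $0$. ∎

Now assume compact integrability, and identify $W\setminus\Theta$ with its image in $X$. Since $h$ is proper, $V$ has a complete flow $\Phi:\mathbb C\times W\to W$. By (C2), each orbit meets $\Theta$ at a discrete set of times. The next lemma follows an argument of Kowalevski and Adler–van Moerbeke.

**Lemma 2.** For almost every $w\in W\setminus\Theta$ the following holds. Whenever $\Phi_{s_*}(w)\in\Theta$, we have
$$v(\Phi_{s_*+s}w)=s^{-k}(c+O(s)),$$
with $(t(w),c)$ in a principal family.

*Proof.* Let $y$ be a smooth point of $\Theta$ at which $V$ is transverse to $\Theta$. By (C2), this excludes only a nowhere dense analytic subset of $\Theta$. By (C3),
$$z(s,y)=s^kv(\Phi_sy)=\sum_{j\geq0} a_j(y)s^j$$
is holomorphic in $(s,y)$. Put $c=a_0$.

Suppose $c(y)=0$. The dominant solution $s\mapsto\sigma^kv(\Phi_{\sigma+\sigma s}y)$ has initial value $z(\sigma,y)$, which tends to the equilibrium $0$ as $\sigma\to0$. For small $\sigma\ne0$ it is therefore holomorphic on $|s|\le2$. So $v(\Phi_sy)$ has no pole at $s=0$. Since $\Theta$ is the polar set, $c$ cannot vanish on an open subset of $\Theta$.

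Let $\Theta'$ be the set of smooth transverse points with $c\ne0$. Then $\Theta\setminus\Theta'$ is a countable union of submanifolds of codimension at least two in $W$. Its saturation by the flow has measure zero. It remains to treat $y\in\Theta'$.

In the $n$-dimensional space $T_y\Theta$, put $T_0=\ker dt$ and $T_{j+1}=T_j\cap\ker da_j$. By (C1), $\bigcap_jT_j=0$. For $\xi\in T_j$, the variation $\zeta=\partial_\xi z$ satisfies
$$s\zeta'=(k+\partial_vg(t,z))\zeta,$$
so $(K-j)\,da_j(\xi)=0$. Thus $T_j/T_{j+1}$ embeds in $\ker(K-j)$. Since $-1$ is also an eigenvalue,
$$n-1\le\dim T_0\le\sum_{j\ge0}\dim\ker(K-j)\le n-1 .$$
Equality holds throughout. So $K$ is diagonalizable with the required spectrum, which is locally constant in $y$. Moreover, $y\mapsto(t,c)$ has constant rank $1+m_0$.

The Jacobian of $kc+g(t,c)$ with respect to $c$ is $K$, of rank $n-m_0$. Hence $\mathcal C$ lies locally in a manifold of dimension $1+m_0$. The map $y\mapsto(t,c)$ is a submersion into that manifold, so its local image is a principal family. ∎

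## 3. Proof of sufficiency in Theorem A

Assume that the test is passed. We use two theorems of several complex variables. Plurisubharmonic (psh) functions are allowed to be identically $-\infty$.

**Hartogs–Levi theorem** (see [S1]). Let $Y\subset\mathbb C^N$ be a domain, and let $\varphi$ be holomorphic near $\{0\}\times Y$ in $\mathbb C\times Y$. Let $\rho(p)$ be the supremum of the $r$ such that $\varphi$ extends meromorphically to $\{|s|<r\}\times U$ for some neighbourhood $U$ of $p$. Then $-\log\rho$ is psh.

**Siu's theorem** [S2]. If $\psi$ is psh, the points $p_0$ near which $\psi(p)\le\log|p-p_0|+O(1)$ form a closed analytic set. These are the points of Lelong number at least $1$.

### 3.1 The radius of meromorphy

Let $\varphi(s,p)$ be the local flow of (3), and let $\rho(p)$ be the least of the radii of its components. For $p=(t,v,\varepsilon)$ put
$$R(p)=\min\Big(\rho(p),\ \frac{\operatorname{dist}(t,\partial\Omega)}{|\varepsilon|}\Big)\in(0,\infty],\qquad\psi=-\log R .$$
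Since $-\log\operatorname{dist}(t,\partial\Omega)$ is subharmonic, $\psi$ is psh on $Y$. In particular, $R$ is lower semicontinuous.

For fixed $p$, the map $\varphi(\cdot,p)$ is a meromorphic solution on $|s|<R(p)$. Wherever this solution is finite, $\varphi$ is holomorphic in both variables. This follows from holomorphic dependence on initial data along a path that avoids the poles.

**Lemma 3.** Let $v(s)=s^{-k}(c+O(s))$ be a meromorphic solution of the dominant system at $t=t_1$, with $(t_1,c)$ in a principal family. Then $R(t_1,v(s),0)$ has a positive lower bound for small $s\neq0$.

*Proof.* Let $\pi_j$ be the spectral projection onto $\ker(K-j)$. It is holomorphic on the principal family. Let $\mathcal Q$ be the total space of the bundle $\bigoplus_{j\ge1}\ker(K-j)$ over that family. Its dimension is $1+\sum_{j\ge0}m_j=n$.

For $q=(t_1,c,(r_j))\in\mathcal Q$ and $\varepsilon\in\mathbb C$, define recursively
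$$a_j=r_j+(j-K+\pi_j)^{-1}(1-\pi_j)E_j .$$
These coefficients are holomorphic in $(q,\varepsilon)$. The obstructions $\pi_jE_j$ vanish for $\varepsilon\ne0$ by the test, and hence for $\varepsilon=0$ by continuity. We obtain every power series solution $z(s;q,\varepsilon)$ of (4) with leading term in the family, each exactly once. The given solution corresponds to some $(q_0,0)$.

By Lemma 1(a), $z$ is holomorphic for $|s|<4\delta$ and $(q,\varepsilon)$ in a neighbourhood $\mathcal N$ of $(q_0,0)$. Shrink $\mathcal N$ so that $t_1+\varepsilon s\in\Omega$ there, and put
$$\Psi(s,q,\varepsilon)=\big(t_1+\varepsilon s,\ s^{-k}z(s;q,\varepsilon),\ \varepsilon\big).$$

This map is injective on $\{0<|s|<\delta\}\times\mathcal N$. Indeed, if $\Psi(s,q,\varepsilon)=\Psi(s',q',\varepsilon)$, uniqueness of solutions gives
$$\Psi(s+\xi,q,\varepsilon)=\Psi(s'+\xi,q',\varepsilon)\qquad(|\xi|<3\delta).$$
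Each side has exactly one pole, so $s=s'$. Comparing expansions then gives $q=q'$.

Source and target both have dimension $n+2$, so $\Psi$ is biholomorphic onto an open subset of $Y$. On that subset, the formula $\varphi(\xi,\Psi(s,q,\varepsilon))=\Psi(s+\xi,q,\varepsilon)$ shows that $R\ge3\delta$. ∎

**Lemma 4.** Let $p\in Y$ and $r>0$. Suppose that for every $\theta$ with $|\theta|=1$ there are real numbers $0=\sigma_0<\dots<\sigma_\ell$, with $\sigma_\ell\ge r$, and points $p_0=p,p_1,\dots,p_\ell\in Y$ such that
$$\sigma_{j+1}-\sigma_j<R(p_j),\qquad p_{j+1}=\varphi\big((\sigma_{j+1}-\sigma_j)\theta,\,p_j\big).$$
Then $R(p)\ge r$.

*Proof.* For $p'$ near $p$, the same formula defines points $p_j'$ depending holomorphically on $p'$. The maps $\varphi(s-\sigma_j\theta,p_j')$ continue one another. So $\varphi$ extends meromorphically, with $t$-component in $\Omega$, to $N_\theta\times U_\theta$. Here $N_\theta$ is a convex neighbourhood of $[0,r\theta]$ and $U_\theta$ is a ball about $p$.

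Finitely many $N_\theta$ cover $\{|s|\le r\}$. The extensions agree on overlaps, since these are connected and contain $(0,p)$. ∎

### 3.2 Step 1: $R=\infty$ on $X\times\{0\}$

Let $w$ be as in Lemma 2. On any segment starting at $0$, the dominant solution through $w$ has finitely many poles. By Lemma 3 and lower semicontinuity, $R$ has a positive lower bound at the finite points of the solution along that segment. Lemma 4 gives $R(w,0)=\infty$.

Thus the psh function $\psi|_{X\times\{0\}}$ equals $-\infty$ on a set of positive measure. Since $X$ is connected, it is identically $-\infty$. This is why lower balances need no separate test.

### 3.3 Step 2: an estimate near one level set

We claim that there are a nonempty open set $U_0\subset X$ and constants $c_0,\varepsilon_0>0$ such that
$$R(w,\varepsilon)\ge c_0/|\varepsilon|\qquad(w\in U_0,\ 0<|\varepsilon|<\varepsilon_0).\tag{5}$$

Fix $w_0\in W\setminus\Theta$, and choose $\beta>0$ so small that
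$$W_0=\{w\in W:|h(w)-h(w_0)|\le2\beta\}$$
is compact. By (C2), for every $w\in W_0$ and $|\theta|=1$ there is $\sigma\in[1,2]$ with $\Phi_{\sigma\theta}(w)\notin\Theta$. By compactness in $(w,\theta)$, we can always choose $\sigma$ so that this point lies in one fixed compact set $L\subset W\setminus\Theta$. Enlarge $L$ to contain $w_0$, and let $L'\subset W\setminus\Theta$ be a compact neighbourhood of $L$.

By Step 1 and semicontinuity, $R(w,\varepsilon)>2$ for $w\in L'$ and small $\varepsilon$. The set
$$S=\{(s,w):|s|\le2,\ w\in L',\ \Phi_s(w)\in L\}$$
is compact, and $\varphi$ is holomorphic near $S\times\{0\}$. Hence, uniformly for $(s,w)\in S$,
$$\varphi(s,(w,\varepsilon))=(w',\varepsilon),\qquad w'=\Phi_s(w)+O(\varepsilon).$$
Since $h\circ\Phi_s=h$, there are $C,\varepsilon_0>0$ such that, for $|\varepsilon|<\varepsilon_0$,
$$w'\in L',\qquad |h(w')-h(w)|\le C|\varepsilon|.\tag{6}$$

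Let $U_0=\{w\in\operatorname{int}L':|h(w)-h(w_0)|<\beta\}$, and fix $\theta$. From any point of $L'\cap W_0$ we can advance by a time $\sigma\theta$, with $1\le\sigma\le2$, so that (6) holds. Starting in $U_0$, we remain in $L'\cap W_0$ after $j$ steps whenever $jC|\varepsilon|\le\beta$. We can therefore make more than $\beta/(C|\varepsilon|)$ steps. Lemma 4 gives (5) with $c_0=\beta/C$.

### 3.4 Step 3: the estimate holds everywhere

By (5), $\psi\le\log|\varepsilon|+O(1)$ near each point of $U_0\times\{0\}$. So $\psi$ has Lelong number at least $1$ there. By Siu's theorem, the same holds at every point of the connected hypersurface $X\times\{0\}$.

For each $x\in X$, the function $\psi(x,\varepsilon)-\log|\varepsilon|$ is therefore bounded above near $\varepsilon=0$. It extends subharmonically across $0$, and the maximum principle gives
$$\psi(x,\varepsilon)\le\log|\varepsilon|+\max_{|\eta|=1}\psi(x,\eta)\qquad(0<|\varepsilon|\le1).$$

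Let $T\subset\Omega$ be compact. Since $\psi$ is bounded above on compact sets, there is $r_T>0$ such that
$$R(t_1,v,\varepsilon)\ge r_T/|\varepsilon|\qquad(t_1\in T,\ |v|\le1,\ 0<|\varepsilon|\le1).\tag{7}$$

Now take any $t_1\in T$ and any initial value $u^0\in\mathbb C^n$. Choose $0<\varepsilon\le1$ with $|\varepsilon^ku^0|\le1$, and let $v(s)$ solve (3) with initial point $(t_1,\varepsilon^ku^0,\varepsilon)$. By (7), the solution
$$u(t)=\varepsilon^{-k}v\big((t-t_1)/\varepsilon\big),\qquad u(t_1)=u^0,$$
is meromorphic on $|t-t_1|<r_T$. **This radius does not depend on $u^0$.**

Given a path in $\Omega$, let $T$ be a compact neighbourhood of it. Restarting at points that are not poles, we continue any solution along the whole path in finitely many steps. This proves Theorem A. ∎

## 4. Scope of Theorem A

**Proposition 5.**

(a) For an a.c.i. dominant system, (C2) can be arranged by shrinking $W$ and changing $h$.

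(b) If each $g(t,\cdot)$ vanishes only at $0$, then (C3) follows from (C1) and (C2), and $m_0=0$ on every principal family.

*Proof.* (a) Write the fibres as $\mathbb C^m/\Lambda_b$, with $V$ equal to the constant vector $\omega(b)$, and identify the lattices over the ball. For each primitive sublattice $\Lambda'$, consider the closed set of $b$ for which $\mathbb R\Lambda'_b$ is a complex subspace containing $\omega(b)$. By Baire's theorem, we can choose $b_0$ on the boundary of none of these sets, with its fibre not contained in $\Theta$.

The analytic Zariski closures of the orbits over $b_0$ are the cosets of a subtorus $A$. By the choice of $b_0$, this subtorus extends to a family of subtori tangent to $V$ over a neighbourhood of $b_0$. Replace $h$ by the quotient map by this family, which is proper.

Some coset of $A$ is not contained in $\Theta$, and then none of its orbits is. The union of the orbits contained in $\Theta$ is closed, so its image under $h$ is closed. Restrict to a small ball that misses this image.

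(b) Suppose a dominant solution has poles of orders $p_i$ at $0$, with $\mu=\max p_i/k_i>1$. As $s\downarrow0$, we have $s^{\mu k}v(s)\to c\ne0$, whereas
$$g(t,s^{\mu k}v)=s^{\mu(k+1)}v'=O(s^{\mu-1}).$$
Thus $g(t,c)=0$, a contradiction. Applying this at generic points of $\Theta$ proves (C3).

Similarly, for fixed $t$, an unbounded sequence of solutions of $kc+g(t,c)=0$ would give a nonzero zero of $g(t,\cdot)$ after weighted rescaling. This algebraic set is therefore finite, so $m_0=0$. ∎

**Examples.** The dominant systems of $P_{\rm I}$ and $P_{\rm II}$ are $y''=6y^2$ and $y''=2y^3$. That of $P_{\rm IV}$ has Hamiltonian $pq(p-q)$. All three are compactly integrable, with elliptic level curves.

The same holds for the Euler top with weights $(1,1,1)$ and arbitrary nonvanishing time-dependent coefficients. Its perturbations include the gyrostat form of $P_{\rm VI}$ due to Levin, Olshanetsky and Zotov. In each case, Theorem A decides the Painlevé property for every lower-order perturbation with holomorphic coefficients.

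In higher dimension, the theorem produces Painlevé equations from autonomous integrable systems.

**Corollary 6.** Let $u=(q,p)$, where the weights of $q_i$ and $p_i$ sum to $d-1$ for every $i$. Let $H(u)$ be a polynomial of weighted degree $d$ with leading part $H_0$, and let $G(u)$ have weighted degree at most $2$. Assume that:

1. the Hamiltonian field of $H_0$ is a.c.i. and vanishes only at $0$;
2. for every constant $\alpha$, the system with Hamiltonian $H+\alpha G$ passes the test, and $G$ has zero residue along its principal balances.

Then all solutions of the nonautonomous system with Hamiltonian $H+tG$ are meromorphic on $\mathbb C$.

*Proof.* The system is Fuchsian, and $d\geq3$. By Theorem A and Proposition 5, it suffices to check the test.

The spectrum of $K$ is symmetric under $j\mapsto d-1-j$ [HY, §4.3]. Since $m_0=0$, it consists of the simple eigenvalues $-1$ and $d$, together with integers in $[1,d-2]$.

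Put $s=t-t_1$. The term $sG$ of the Hamiltonian first enters (2) at $j=d-1$. The earlier equations are those for $H+t_1G$, and are solvable. So only $j=d$ needs checking.

The covector $dH_0(c)$ is nonzero. Differentiating $dH_0\cdot g=0$ and using Euler's identity shows that it is a left eigenvector of $K$ with eigenvalue $d$. The remaining condition is therefore $dH_0(c)E_d=0$.

Let $\tilde u$ be the Laurent series truncated after $a_{d-1}$. Then $f(t,\tilde u)-\tilde u'=s^{d-k-1}(E_d+O(s))$, so
$$\frac d{dt}\big(H(\tilde u)+tG(\tilde u)\big)=G(\tilde u)-s^{-1}dH_0(c)E_d+O(1).$$
Taking residues gives $dH_0(c)E_d=\operatorname{Res}G(\tilde u)$. This residue involves only $c$ and $a_1$. It therefore equals the autonomous residue, which is zero. ∎

For instance, the stationary KdV equation of order $2m$ is Hamiltonian with $d=2m+4$, and its constant term corresponds to $G=y$. Its dominant system is a hyperelliptic Mumford system whose only equilibrium is $0$. Its solutions are, up to normalization, second logarithmic derivatives of entire functions (Segal–Wilson), so they have no residues. Corollary 6 thus gives the Painlevé property of the whole first Painlevé hierarchy, a result Shimomura obtained by isomonodromy.

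**Compactness matters.** In Theorem A, compact integrability cannot be replaced by the Painlevé property of the dominant system. Take weights $(1,1,1)$ and
$$x'=y,\qquad y'=xy,\qquad z'=\sqrt2\,xz.$$
The dominant system has $x'=0$, so all its solutions are entire. Also $\mathcal C=\varnothing$, so the test for these weights is passed. Yet $(-2/t,\,2/t^2,\,t^{-2\sqrt2})$ is a branched solution.

## 5. Proof of Theorem B

From now on, (1) is any system with the Painlevé property.

### 5.1 The complex manifold

For a disc $\Delta\subset\Omega$ and a point $t_1\in\Delta$, define a map $\Delta\times\mathbb C^n\to M$. It sends $(t,x)$ to the germ at $t$ of the meromorphic solution on $\Delta$ with $u(t_1)=x$.

These maps are injective, and countably many of them cover $M$. The transition maps are holomorphic on open sets, by holomorphic dependence on initial data along paths avoiding poles. Any two points over the same $t$ lie in a common chart, so $M$ is Hausdorff. In each chart $D=\partial_t$, and paths lift by the Painlevé property.

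Rothstein's theorem (see [S1]) states that a function holomorphic near $\{t_1\}\times\mathbb C^n$, which extends meromorphically to $\Delta$ for each fixed $x$, is meromorphic on $\Delta\times\mathbb C^n$. Hence the $u_i$ are meromorphic on $M$. They are all holomorphic near a point exactly when that point lies in $X$. No orbit lies in $M\setminus X$, because poles are isolated. This proves (a).

For the rest of the section, assume the hypotheses of (b).

### 5.2 Uniform bounds

A *Hardy field* is a field of germs at $+\infty$ of differentiable real functions that is closed under differentiation. We use the following theorem of Aschenbrenner, van den Dries and van der Hoeven.

**Theorem.** If $\mathcal H$ is a maximal Hardy field, then every subset of $\mathbb R^m$ that is first-order definable, with parameters, in the ordered differential field $\mathcal H$ is semialgebraic.

Indeed, $\mathcal H$ has constant field $\mathbb R$ and is elementarily equivalent to the field of transseries [ADH2]. In all such fields, definable sets of constants are semialgebraic [ADH1, §16.6].

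**Lemma 7.** There is an integer $\kappa$ such that every pole of every solution has order at most $\kappa$, and the map
$$\tau:M\to\mathbb C^{1+n(2\kappa+1)},\qquad(t_0,\gamma)\mapsto(t_0,\gamma_{-\kappa},\dots,\gamma_\kappa),$$
recording Laurent coefficients, is injective. Its image is real semialgebraic.

*Proof.* The germs $a(1/x)$, where $a$ is a real meromorphic germ at $0$, form a Hardy field. Let $\mathcal H$ be a maximal Hardy field containing it. Consider the definable set of pairs $(t_0,y)\in\Omega\times\mathcal H[\sqrt{-1}]^n$ satisfying
$$-x^2\,dy/dx=f(t_0+1/x,\,y).$$
Every point of $M$ gives such a pair. Conversely, such a pair is a true solution on a segment $(t_0,t_0+\delta)$, and by the Painlevé property it extends meromorphically to $t_0$. So this definable set is exactly $M$.

The order at $t_0$ of a nonzero meromorphic germ $w$ is the unique constant $\nu$ such that $|x(dw/dx)/w+\nu|$ is smaller than every positive constant. This is a first-order condition.

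Consider the set of orders of all nonzero germs $y_i$ and $y_i-\tilde y_i$, where $(t_0,y)$ and $(t_0,\tilde y)$ range over $M$. It is definable, hence semialgebraic. It is also contained in $\mathbb Z$, so it is finite. This gives $\kappa$.

Finally, the coefficients $\gamma_j$ are characterized by the condition that $x^\kappa\big(y-\sum_{|j|\le\kappa}\gamma_jx^{-j}\big)$ tends to $0$. Thus $\tau(M)$ is definable, hence semialgebraic. ∎

### 5.3 Algebraic resolution of an arbitrary pole

An **algebraic chart** is a smooth affine variety $U$ with regular maps $t:U\to\Omega$, $P:U\to\mathbb C^n$, $Q:U\to\mathbb C$ and a regular vector field $D_U$, such that:

- $(t,P/Q)$ is an étale map from $U^\circ=\{Q\ne0\}$ to $X$ carrying $D_U$ to $D$;
- no orbit of $D_U$ lies in $\{Q=0\}$.

The orbit through a point of $U$ gives a meromorphic solution germ. This defines a map $\chi:U\to M$ commuting with the local flows. It is a local biholomorphism on $U^\circ$. Every point flows into $U^\circ$ in arbitrarily short time, so $\chi$ is a local biholomorphism everywhere.

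**Lemma 8.** Every point of $M$ lies in the image of an algebraic chart.

We use Artin's approximation theorem [A]: a formal power series solution of a finite polynomial system can be approximated to any order by a solution in algebraic power series. We apply it after truncating modulo a power of a Weierstrass polynomial. This device comes from Artin's work and from Drinfeld's work on arc spaces.

*Proof.* The space $X$ is itself a chart. So consider a point $(0,\gamma)\notin X$, after translating $t$.

By §5.1, the nearby solutions form a meromorphic family
$$u(t,x)=P(t,x)/Q(t,x),\qquad x\in(\mathbb C^n,0),$$
with $u(t,0)=\gamma$ and $\det\partial_xu(t,0)\not\equiv0$. Here $P$ is holomorphic, and $Q$ is a Weierstrass polynomial in $t$ of degree $N\geq1$. Let $\mu$ be the order at $t=0$ of the holomorphic function $\det(Q^2\partial_xu)(t,0)$.

Choose $e\ge\max(2,\deg_uf)$ and a common denominator $a(t)$ of the coefficients of $f$, with $a(0)\ne0$. The expression
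$$\mathcal E(P,Q)=a(t)\,Q^e\big[(P/Q)_t-f(t,P/Q)\big]$$
is polynomial in $t,P,Q,P_t,Q_t$. Let $r$ be large compared with $N,\mu,e,\kappa$.

*Step 1: an algebraic approximate solution.* Let $P_1$ be the Weierstrass remainder of $P$ modulo $Q^{r+1}$. Since $\mathcal E(P,Q)=0$, the power $Q^r$ divides $\mathcal E(P_1,Q)$. By uniqueness of Weierstrass division, it does so in $\mathbb C\{x\}[t]$.

This divisibility is a finite system of polynomial equations in the coefficients of $P_1$ and of the monic polynomial $Q$. Artin's theorem gives a solution $\tilde P,\tilde Q$ whose coefficients are algebraic power series in $x$, agreeing with those of $P_1,Q$ modulo $(x)^2$.

Put $\tilde u=\tilde P/\tilde Q$. Writing $\mathcal O$ for unspecified holomorphic germs, we have
$$\tilde u_t-f(t,\tilde u)=\tilde Q^{\,r-e}\mathcal O.\tag{8}$$
The matrix $Z=\tilde Q^2\partial_x\tilde u$ is holomorphic, and at $x=0$ it agrees with $Q^2\partial_xu$ modulo $t^{Nr}$. So $J=\det Z$ satisfies $\operatorname{ord}_tJ(t,0)=\mu$.

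*Step 2: $J$ divides $\tilde Q^\mu$.* Differentiating (8) in $x$ and using Jacobi's formula gives
$$J_t=AJ+\tilde Q^{\,r-e+1}\mathcal O,\qquad A=\operatorname{tr}\partial_uf(t,\tilde u)+2n\,\tilde Q_t/\tilde Q.\tag{9}$$

Fix a small circle $|t|=\delta$. For small $x$, it encloses all roots of $\tilde Q(\cdot,x)$ and exactly $\mu$ zeros of $J(\cdot,x)$. At a root of $\tilde Q(\cdot,x)$, the error term in (9) divided by $J$ is holomorphic in $t$, because $r-e+1\ge\mu$. So the order of $J$ at that root equals the residue of $A$ there.

The number of zeros of $J(\cdot,x)$ located at roots of $\tilde Q(\cdot,x)$ is therefore
$$\frac1{2\pi i}\oint_{|t|=\delta}A\,dt .$$
This integer is continuous in $x$ and equals $\mu$ at $x=0$. Hence all zeros of $J(\cdot,x)$ in the disc are roots of $\tilde Q(\cdot,x)$. Thus $\tilde Q^\mu/J$ is holomorphic in $t$ for each $x$, and it is jointly holomorphic by Cauchy's formula.

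*Step 3: the vector field is regular.* By Step 2, $(t,x)\mapsto(t,\tilde u)$ is a local biholomorphism off $\{\tilde Q=0\}$. The pullback of $D$ is
$$\tilde D=\partial_t+\big(\tilde Q^2Z^{-1}(f(t,\tilde u)-\tilde u_t)\big)\cdot\partial_x
=\partial_t+\tilde Q^{\,r'}\mathcal O\cdot\partial_x,$$
where $r'=r-e+2-\mu$. So $\tilde D$ is holomorphic.

Its orbit through the origin satisfies $x(t)=O(t^{r'+1})$. Consequently
$$\tilde Q(t,x(t))=t^N+O(t^{r'+1}),\qquad \tilde u(t,x(t))=\gamma(t)+O(t^{r'+1-2N}).$$
The function $\tilde u(t,x(t))$ is an exact solution of (1). For large $r$, Lemma 7 shows that it equals $\gamma$.

*Step 4: the chart.* The germs $\tilde P,\tilde Q$ are regular functions on an affine étale neighbourhood $U$ of the origin in $(t,x)$-space. The analytic local ring is faithfully flat over the algebraic one, so after shrinking $U$, the function $J$ divides $\tilde Q^\mu$ on $U$. After shrinking again, $\tilde D$ is regular on $U$ and $(t,\tilde u)$ is étale off $\{\tilde Q=0\}$.

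Finally, $\tilde D^N\tilde Q\ne0$ at the base point, and we shrink $U$ so that it vanishes nowhere. Then no orbit lies in $\{\tilde Q=0\}$. So $U$ is an algebraic chart whose image contains $(0,\gamma)$. ∎

### 5.4 Finitely many charts suffice

Let $U$ be an algebraic chart. The Laurent series attached to $p\in U$ is
$$\frac{\sum_j(D_U^jP)(p)\,s^j/j!}{\sum_j(D_U^jQ)(p)\,s^j/j!}.$$
Stratify $U$ by the order of the denominator. By Noetherianity there are finitely many strata, and on each of them the Laurent coefficients are regular functions. By Chevalley's theorem, $\tau(\chi(U))$ is Zariski constructible.

By Lemma 8 and second countability, countably many such sets cover the semialgebraic set $\tau(M)$.

*If a semialgebraic set $S$ is covered by countably many constructible sets, then finitely many of them cover it.* We prove this by induction on $\dim S$. By cell decomposition, we may assume that $S$ is a connected real-analytic cell. We may also assume that the covering sets have the form $Z_i\setminus Z_i'$, with $Z_i$ and $Z_i'$ algebraic. One of them meets $S$ in a set of positive measure in $S$. Then $S\subset Z_i$ and $S\not\subset Z_i'$. The uncovered part $S\cap Z_i'$ has smaller dimension, and induction applies.

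Since $\tau$ is injective, finitely many algebraic charts cover $M$.

### 5.5 Gluing

Let $U$ be the disjoint union of these finitely many charts and $X$. Put
$$\Gamma=\{(p,p')\in U\times U:\chi(p)=\chi(p')\}.$$
This is a closed complex submanifold, and both projections to $U$ are local biholomorphisms. Hence the algebraic variety $U^\circ\times_XU^\circ$ is dense in $\Gamma$.

The classical closure of a constructible set is Zariski closed. So $\Gamma$ is a smooth closed algebraic subvariety of $U\times U$, and it is an étale equivalence relation on $U$.

The quotient $U/\Gamma$ is a smooth separated algebraic space of finite type with analytification $M$. The map $X\to U/\Gamma$ is étale and injective, hence an open immersion. The fields $D_U$ descend to an algebraic vector field extending $D$. Together with Lemma 7, this proves Theorem B. ∎

I do not know whether $M$ is always quasi-projective.

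## References

The references and attributions are given from memory.

- **[A]** M. Artin, Algebraic approximation of structures over complete local rings, *Publ. Math. IHÉS* 36 (1969).
- **[ADH1]** M. Aschenbrenner, L. van den Dries, J. van der Hoeven, *Asymptotic Differential Algebra and Model Theory of Transseries*, Ann. of Math. Studies 195, 2017.
- **[ADH2]** M. Aschenbrenner, L. van den Dries, J. van der Hoeven, The theory of maximal Hardy fields, arXiv:2408.05232.
- **[AvM]** M. Adler, P. van Moerbeke, The complex geometry of the Kowalewski–Painlevé analysis, *Invent. Math.* 97 (1989).
- **[C]** H. Chiba, Kovalevskaya exponents and the space of initial conditions of a quasi-homogeneous vector field, *J. Differential Equations* 259 (2015).
- **[DSS]** A. Domrin, M. Shumkin, B. Suleimanov, Meromorphy of solutions for a wide class of ordinary differential equations of Painlevé type, *J. Math. Phys.* 63 (2022).
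- **[ES]** N. Ercolani, E. Siggia, Painlevé property and geometry, *Physica D* 34 (1989).
- **[FH]** G. Filipuk, R. Halburd, Movable algebraic singularities of second-order ordinary differential equations, *J. Math. Phys.* 50 (2009).
- **[HY]** J. Hu, M. Yan, Painlevé test and the resolution of singularities for integrable equations, arXiv, 2013.
- **[K]** T. Kecker, Polynomial Hamiltonian systems with movable algebraic singularities, *J. Anal. Math.* 129 (2016).
- **[S1]** Y.-T. Siu, *Techniques of Extension of Analytic Objects*, Dekker, 1974.
- **[S2]** Y.-T. Siu, Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, *Invent. Math.* 27 (1974).
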